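# Every Ricci flow on a closed manifold has an initial distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a smooth Ricci flow $g(t)$, $0<t\le T$, on a closed manifold of any dimension. We prove that the distance $d_t(x,y)$ has a finite limit as $t\downarrow0$ for all $x,y$ in a set of full measure. Nothing is assumed about curvature, volume, diameter or entropy near $t=0$. An example on the two-sphere shows that the exceptional set can be nonempty.

The proof rests on a distortion estimate with optimal leading constant: the loss of distance between two points is controlled by the time integral of the square root of the scalar curvature at those two points. We combine this with a bound on volume growth to show that the integral is finite almost everywhere, with Gaussian tails whose constants depend only on the dimension.

## 1. Introduction

In [14], Simon and Topping study Ricci flows $g(t)$, defined for $t>0$, whose Ricci curvature lies between $-\alpha$ and $c/t$. They show that the distances $d_t$ converge as $t\downarrow0$, so that the flow comes out of a metric space. The estimates behind this go back to Hamilton [9] and Perelman [13], Lemma 8.3. The problem we address is whether any curvature hypothesis is needed. Given an arbitrary Ricci flow on a closed manifold for $0<t\le T$, do its distances converge at time zero?

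We prove that they do, outside a set of points of measure zero (see Theorem 8 for the full statement). The first step is the inequality
$$
d_s(x,y)-d_t(x,y)\le\sum_{z=x,\,y}\ \int_s^t\sqrt{R(z,\tau)+\frac{n}{2(\tau-s)}}\;d\tau ,\qquad s<t,
$$
where $n$ is the dimension and $R$ is the scalar curvature (Theorem 2). The second step is to show that, at almost every point, the integral stays bounded as $s\downarrow0$ (Theorem 7).

Distance distortion under scalar curvature bounds has been studied by several authors. Bamler and Zhang [5, 6] proved two-sided estimates for flows with bounded scalar curvature, with constants depending on the entropy. Li, Qu, Song and Wu [10] recently removed the dependence on the entropy. Wang and Zhang [18], Lemma 4.3, following Fang and Li, need only a Type I bound on $R$ at the two points, together with a lower bound on the Nash entropy.

Of these, [10] is closest to our first step. As is done there, we evolve a distance function by the heat equation and integrate a bound for its Laplacian, of a kind first proved in [5], Lemma 3.1. Our bound involves only the value of $R$ at the point in question, and it is this feature that allows us to drop all hypotheses on the flow.

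More is known for special initial data. Deruelle, Guedj, Guenancia and Zeriahi [7] give conditions on a positive current under which the Kähler–Ricci flow attains a metric space at time zero. Flaim and Royo Abrego [8] treat surfaces of bounded integral curvature without cusps. On the other hand, Topping and Yin [17] start the flow from any nonatomic Radon measure on a surface, and such a flow comes with no candidate for an initial distance.

One can also compare different times without curvature assumptions by letting points diffuse. Brownian motions running backward along the flow can be coupled so that their distance does not increase; see [2, 12]. This is the basis of Bamler's theory [3, 4]. A fixed point of $M$, however, may travel far from the Brownian motion started there, as happens at the tip of a thin cigar. Our estimates show that fixed points which travel far have small volume.

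We now describe the contents. Section 2 proves the bound for the heat equation, and Section 3 deduces the distortion estimate. In Section 4 we construct a flow on the sphere for which the distance between the poles has no limit. Section 5 improves Bamler's Gaussian bound for the volume of balls. Section 6 uses this to control the scalar curvature at almost every point, and Section 7 contains the convergence theorem and its consequences.

The argument is not symmetric in time. At a final singular time we obtain convergence only under an integrability condition on $\sqrt{R_+}$ (Corollary 4), and we do not know whether it can be removed.

## 2. The heat equation along Ricci flow

### 2.1. Evolution equations

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, and $g(t)$ is a smooth solution of $\partial_tg=-2\operatorname{Ric}$. We write $d_t$, $B_t$, $dV_t$ and $\operatorname{Vol}_t$ for the distance, open balls, volume element and volume of $g(t)$, and we put $\Box=\partial_t-\Delta$. Recall that
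$$
\partial_t\,dV_t=-R\,dV_t,\qquad \Box R=2|\operatorname{Ric}|^2. \tag{1}
$$
If $\Box u=0$, then
$$
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad \Box\Delta u=2\langle \operatorname{Ric},\nabla^2u\rangle. \tag{2}
$$

By the maximum principle, a smooth function $Q$ on $M\times[s,t]$ with $\Box Q\ge\frac2nQ^2$ satisfies
$$
Q(\cdot,\tau)\ge-\frac{n}{2(\tau-s)},\qquad s<\tau\le t. \tag{3}
$$
In particular, a flow on $(0,T]$ has $R\ge-n/(2t)$.

**Convention.** The letters $c$ and $C$ stand for positive constants that depend only on $n$ and need not be the same at each occurrence. Null sets are those of any smooth volume element on $M$.

### 2.2. The time derivative of a Lipschitz solution

The three quantities in (1) and (2) can be combined so that the right-hand sides form a perfect square. The combination has one free parameter, which we optimize at each point.

**Theorem 1.** *Let $g$ be a Ricci flow on $M\times[s,t]$, and let $u$ be a smooth solution of $\Box u=0$ with $|\nabla u|\le1$ at time $s$. Then, at each time $\tau\in(s,t]$, we have $|\nabla u|\le1$ and*
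$$
(\partial_\tau u)^2\le\Big(R+\frac{n}{2(\tau-s)}\Big)\big(1-|\nabla u|^2\big). \tag{4}
$$

*Proof.* By (2), $\max|\nabla u|$ is nonincreasing. Replacing $u$ by $\theta u$ and letting $\theta\uparrow1$ at the end, we may assume that $D=1-|\nabla u|^2$ is positive on $M\times[s,t]$.

For a constant $\lambda\in\mathbb R$, put $Q_\lambda=R+2\lambda\Delta u+\lambda^2D$. Equations (1) and (2) give
$$
\Box Q_\lambda=2|\operatorname{Ric}+\lambda\nabla^2u|^2\ge\frac2n(R+\lambda\Delta u)^2 .
$$
Consider the smooth function
$$
Q=\min_{\lambda}Q_\lambda=R-\frac{(\Delta u)^2}{D}.
$$
Fix a point of $M\times(s,t)$, and let $\lambda$ be the value of $-\Delta u/D$ there. The function $Q_\lambda-Q$ is nonnegative and vanishes at this point, so $\Box Q\ge\Box Q_\lambda$ there. At the same point, $R+\lambda\Delta u=Q$. Hence $\Box Q\ge\frac2nQ^2$ everywhere. Since $\partial_\tau u=\Delta u$, inequality (3) is exactly (4). ∎

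## 3. Distance distortion and the scalar curvature at the endpoints

**Theorem 2.** *For every Ricci flow on $M\times[s,t]$ and all $x,y\in M$,*
$$
d_s(x,y)\le d_t(x,y)+\int_s^t\left(\sqrt{R(x,\tau)+\frac{n}{2(\tau-s)}}+\sqrt{R(y,\tau)+\frac{n}{2(\tau-s)}}\right)d\tau. \tag{5}
$$

*Proof.* For $u$ as in Theorem 1,
$$
u(y,s)-u(x,s)\le u(y,t)-u(x,t)+\int_s^t\big(|\partial_\tau u(x,\tau)|+|\partial_\tau u(y,\tau)|\big)\,d\tau .
$$
By that theorem, this is at most the right-hand side of (5). Now let $u(\cdot,s)$ run through smooth $1$-Lipschitz functions converging uniformly to $d_s(x,\cdot)$. ∎

**Remark.** The coefficient $1$ in front of the integral is optimal. The King–Rosenau solution on $S^2$ is
$$
g(t)=\frac{\sinh(-t)}{\cosh r+\cosh t}\,(dr^2+d\theta^2),\qquad r\in\mathbb R,\quad\theta\in\mathbb R/4\pi\mathbb Z,\quad t<0 .
$$
At its poles $R=\coth(-t)$, and the distance between them is $2|t|+O(1)$ as $t\to-\infty$. For $t=-1$ and $s\to-\infty$, both sides of (5) are therefore asymptotic to $2|s|$. Products with flat tori give examples in every dimension.

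For a flow on $(0,T]$ we introduce the notation
$$
W(x,t)=R(x,t)+\frac n{2t}\ge0,\qquad \Lambda_{s,t}(x)=\int_s^t\sqrt{W(x,\tau)}\,d\tau\quad(0\le s<t\le T).
$$
Since $R\le W$, Theorem 2 gives, for $0<s<t\le T$,
$$
d_s(x,y)\le d_t(x,y)+\Lambda_{s,t}(x)+\Lambda_{s,t}(y)+2\sqrt{2n(t-s)}. \tag{6}
$$
Thus the distance is almost monotone in time wherever $\Lambda_{0,t}$ is small.

**Lemma 3.** *Let $E\subset M$, and suppose that $\sup_E\Lambda_{0,t}\to0$ as $t\downarrow0$. Then $d_t$ converges uniformly on $E\times E$ to a finite pseudometric.*

*Proof.* By (6), we have $d_s\le d_t+\epsilon(t)$ on $E\times E$ for all $s<t$, where $\epsilon(t)\to0$. So $\limsup_{s\downarrow0}d_s$ is finite and at most $\liminf_{t\downarrow0}d_t$. This proves pointwise convergence.

Given $\delta>0$, choose $t$ with $\epsilon(t)\le\delta$, and choose a finite $\delta$-net $N$ of $(E,d_t)$. Then $N$ is a $2\delta$-net of $(E,d_s)$ for every $s\le t$. For $s,s'\le t$ it follows that
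$$
\sup_{E\times E}|d_s-d_{s'}|\le\max_{N\times N}|d_s-d_{s'}|+8\delta .
$$
Hence the convergence is uniform. ∎

When the scalar curvature is controlled everywhere, this already gives convergence at either end of the time interval. Write $R^*(t)=\max_M R_+(\cdot,t)$.

**Corollary 4.** *Let $T<\infty$, and suppose that $\int_0^T\sqrt{R^*(t)}\,dt<\infty$.*

1. *If the flow is defined on $(0,T]$, then $d_t$ converges uniformly on $M\times M$ as $t\downarrow0$.*
2. *If the flow is defined on $[0,T)$, then $d_t(x,y)$ converges in $[0,\infty]$ as $t\uparrow T$, for all $x,y$. If, in addition, $(M,d_{t_j})$ has a compact Gromov–Hausdorff limit along one sequence $t_j\uparrow T$, then $d_t$ converges uniformly.*

*Proof.* The first part is Lemma 3 with $E=M$.

For the second, (5) gives $d_s\le d_t+\epsilon(s)$ for $s<t<T$, where $\epsilon(s)\to0$ as $s\uparrow T$. So the limit $d_T$ exists, and $d_s\le d_T+\epsilon(s)$. Under the additional assumption, the diameters of $(M,d_{t_j})$ are bounded, and so are the cardinalities of their $\delta$-separated subsets, for each $\delta>0$. Thus $d_T$ is finite and $(M,d_T)$ is totally bounded. A finite $\delta$-net for $d_T$ is a $2\delta$-net for $d_s$ once $\epsilon(s)\le\delta$, and we conclude as in Lemma 3. ∎

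**Remark.** The first part covers $R\le At^{-\beta}$ for every $\beta<2$. It fails for $\beta=2$, since the flow that contracts a hyperbolic cusp has curvature of order $t^{-2}$ [16] and unbounded diameter. The hypothesis of the second part allows the Type II rates $(T-t)^{-2+2/k}$ of the degenerate neckpinches in [1].

## 4. Oscillation of the distance for a flow on the sphere

Before turning to general flows, we show that convergence at every pair of points is false, even when the volume is bounded. The example is a chain of smaller and smaller spheres. The neck leading to each sphere first becomes very long, and then disappears together with that sphere.

**Theorem 5.** *There is a smooth Ricci flow on $S^2\times(0,1]$ with bounded area, and there are two points $p_\pm$, such that*
$$
\liminf_{t\downarrow0}d_t(p_-,p_+)<\infty,\qquad\limsup_{t\downarrow0}d_t(p_-,p_+)=\infty .
$$

We use the following form of the smoothing estimate of Topping and Yin [15, 17]. There are universal constants $\epsilon_0,C_0>0$ with this property: if $w|dz|^2$ is a smooth Ricci flow on $\{|z|<3\rho\}\times[0,t]$ whose area at time zero is at most $\epsilon_0t$, then
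$$
w(z,t)\le C_0t/\rho^2\qquad\text{for }|z|\le\rho. \tag{7}
$$

*Proof.* View $S^2$ as the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ together with two poles $p_\pm$. For metrics $v(r,t)(dr^2+d\theta^2)$, the Ricci flow equation is $\partial_tv=(\log v)''$, and the distance between the poles is $\int\sqrt v\,dr$. The function $2(a-t)\operatorname{sech}^2(r-b)$ describes a shrinking round sphere of initial area $8\pi a$.

*Step 1.* Let $a_0=2$ and $b_0=0$. For $j\ge1$, the numbers $0<a_j\le4^{-j}$ and $b_j>\pi$ will be chosen below. Let $v^N$ be the flow with initial value
$$
\sum_{j=0}^N2a_j\operatorname{sech}^2(r-b_j).
$$
A Ricci flow on $S^2$ exists until its area vanishes, so $v^N$ is defined on $[0,1]$. By the comparison principle, $v^N$ increases with $N$.

The initial area measures are all dominated by one finite measure without atoms. So (7), applied in small coordinate discs, bounds these metrics from above on compact subintervals of $(0,1]$. They are bounded from below by $v^0$. By parabolic regularity, they converge smoothly to a Ricci flow $v$ on $S^2\times(0,1]$. The comparison principle and the Gauss–Bonnet theorem give
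$$
v(b_j,t)\ge2(a_j-t),\qquad \int_{\mathbb R}(v-v^j)\,dr=4\sum_{i>j}a_i . \tag{8}
$$
In particular, the area is bounded. Put $L(t)=d_t(p_-,p_+)$.

*Step 2.* Let $j\ge1$ and $t=a_j/2$. By (8), $v\ge2t$ at $r=0$ and at $r=b_j$. The inequality $R\ge-1/t$ reads $(\log v)''\le v/t$.

Choose $k\in(0,\pi/b_j)$ with $k=\cos(kb_j/2)$, and set
$$
h(r)=\frac{2tk^2}{\cos^2\big(k(r-b_j/2)\big)} .
$$
Then $(\log h)''=h/t$ and $h(0)=h(b_j)=2t$. The function $\log h-\log v$ cannot have a positive interior maximum, so $v\ge h$ on $[0,b_j]$. Therefore
$$
L(a_j/2)\ge\int_0^{b_j}\sqrt h\,dr\ge2\sqrt{a_j}\,\log\frac1k\ge2\sqrt{a_j}\,\log\frac{b_j}\pi .
$$
Once $a_j$ has been fixed, we choose $b_j$ so that this is at least $j$.

*Step 3.* Suppose that $a_i$ and $b_i$ have been chosen for $i\le j$. At time zero,
$$
\int\sqrt{v^j}\,dr\le\pi\sum_i\sqrt{2a_i}<11 .
$$
Choose $0<\tau_j\le\min(a_j,1)$ so that this integral is at most $12$ at time $\tau_j$. Next, choose $S_j>2$ so that the initial $v^j$-area of $\{|r|>S_j-\log3\}$ is at most $\epsilon_0\tau_j/2$. We require of all later choices that
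$$
a_i\le2^{j-i}\delta_j\quad(i>j),\qquad\text{where }\ \delta_j=\min\Big(\frac{\epsilon_0\tau_j}{16\pi},\frac1{8S_j}\Big).
$$
This puts finitely many restrictions on each $a_i$.

For every $N$, estimate (7) now applies to $v^N$ at time $\tau_j$ around each pole, with $\rho=e^{-S_j}$. So the set $\{|r|\ge S_j\}$ contributes at most $2\sqrt{C_0}$ to $L(\tau_j)$. By (8) and the Cauchy–Schwarz inequality, the rest contributes at most
$$
12+\int_{-S_j}^{S_j}\sqrt{v-v^j}\,dr\le12+\sqrt{8S_j\delta_j}\le13 .
$$
Thus $L(\tau_j)$ is bounded, while $L(a_j/2)\to\infty$. ∎

## 5. A priori bounds for the volume of balls

### 5.1. What is needed

Suppose that $\Lambda_{t,2t}(x)=\lambda$. By the Cauchy–Schwarz inequality, $\int_t^{2t}W\,d\tau\ge\lambda^2/t$ at $x$. So the volume element at $x$ shrinks at least by a factor of order $e^{-\lambda^2/t}$ between these times. To conclude that such points are rare, we need balls of radius $\lambda$ at time $t$ to have volume much smaller than $e^{\lambda^2/t}$.

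Bamler [3], Theorem 8.1, proves the following. If a Ricci flow on $M$ is defined on $[t-\rho^2,t]$ and satisfies $R\ge-\kappa\rho^{-2}$ there, then
$$
\operatorname{Vol}_tB_t(x,A\rho)\le C(n,\kappa)\,e^{CA^2}\rho^n\qquad(A\ge1). \tag{9}
$$
His statement has one more factor, the exponential of the pointed Nash entropy, which is at most $1$.

The exponent $2$ in (9) is too large for our purpose, and we now lower it. The reason this can be done is that fast volume growth forces negative Ricci curvature along geodesics, and the flow then stretches these geodesics. On negatively curved surfaces, this effect underlies Manning's theorem on volume entropy [11].

### 5.2. The estimate

**Theorem 6.** *For every Ricci flow on $M\times(0,T]$ and all $x\in M$, $t\in(0,T]$ and $r>0$,*
$$
\operatorname{Vol}_tB_t(x,r)\le C\,t^{n/2}\exp\big((r/\sqrt t)^{3/2}\big).
$$

*Proof.* By scaling, it suffices to treat time $1$ for a flow on $(0,1]$. Since $R\ge-2n$ on $[1/4,1]$, estimate (9) with $\rho=1/2$ gives
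$$
\operatorname{Vol}_tB_t(x,r)\le Ce^{Cr^2}\qquad(\tfrac12\le t\le1,\ r>0). \tag{10}
$$

Fix a smooth nondecreasing function $\eta$ with $\eta=1$ on $[0,2]$ and $\eta(\rho)=\rho$ for $\rho\ge3$. For $t\in[1/2,1]$, put
$$
p=p(t)=\tfrac92-3t,\qquad\varphi(\rho,t)=\exp\big(-\eta(\rho)^{p}\big),
$$
so that $p$ decreases from $3$ to $3/2$. A prime on $\varphi$ denotes $\partial_\rho$. Define
$$
Z(x,t)=\int_M\varphi\big(d_t(x,y),t\big)\,dV_t(y),\qquad z(t)=\max_{x\in M}Z(x,t).
$$
The function $z$ is Lipschitz, and $z(1/2)\le C$ by (10). We will show that $z'\le C$ almost everywhere. Then $z(1)\le C$, which gives the theorem.

Fix $t\in(1/2,1)$ at which $z$ is differentiable, and let $x$ be a maximum point of $Z(\cdot,t)$.

*Step 1.* If $y\ne x$ is outside the cut locus of $x$, then $d$ is smooth in all its variables near $(x,y,t)$. By dominated convergence, $\partial_tZ(x,t)$ exists and can be computed under the integral sign. It equals $z'(t)$, because $z-Z(x,\cdot)$ has a minimum at $t$.

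The functions $d_t(\cdot,y)$ are semiconcave where they exceed $1$, uniformly in $y$. Since $\varphi$ is nonincreasing in $\rho$ and constant on $[0,2]$, the functions $\varphi(d_t(\cdot,y),t)$ are uniformly semiconvex. Consider the sum of their symmetric second difference quotients at $x$ along $n$ orthonormal geodesics. It is bounded below uniformly in $y$, and its integral in $y$ is nonpositive because $x$ is a maximum point. Fatou's lemma shows that $\Delta_x[\varphi(d,t)]$ is integrable in $y$, with nonpositive integral.

Using also $R\ge-n$, we obtain
$$
z'(t)\le\int_M\Big(\partial_t\varphi-\varphi''+n\varphi+\varphi'\,(\partial_t-\Delta_x)d\Big)\,dV_t(y). \tag{11}
$$
Here $\varphi$ and its derivatives are evaluated at $(d_t(x,y),t)$.

*Step 2.* Introduce polar coordinates $y=\gamma_\theta(\rho)$ around $x$, where $0<\rho<\rho_\theta$ and $\rho_\theta$ is the cut distance. Write $dV_t=J\,d\rho\,d\theta$, and put $m=\partial_\rho\log J$ and $k=\operatorname{Ric}(\dot\gamma_\theta,\dot\gamma_\theta)$. The Riccati inequality is
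$$
m'+\frac{m^2}{n-1}\le-k .
$$

We combine the first variation in time with the second variation at $x$, as in [13], Lemma 8.3, and [3], Theorem 3.5. Let $\zeta(r)=\cos(\pi r/2)$ and $\chi(r)=\sin(\pi r/2)$ on $[0,1]$, and let $\zeta=0$ and $\chi=1$ for $r\ge1$. For $\rho>1$,
$$
\partial_td=-\int_0^\rho k\,dr,\qquad\Delta_xd\le\int_0^\rho\big((n-1)\zeta'^2-\zeta^2k\big)\,dr .
$$
Since $\zeta^2+\chi^2=1$, it follows that
$$
\begin{aligned}
(\partial_t-\Delta_x)d&\ge\int_0^\rho\chi^2\Big(m'+\frac{m^2}{n-1}\Big)dr-C\\
&=m(\rho)+\int_0^\rho\Big(\frac{\chi^2m^2}{n-1}-2\chi\chi'm\Big)dr-C .
\end{aligned}
$$
There is no boundary term at $0$, because $\chi^2m\to0$ there. On $[0,1]$, the last integrand is at least $-(n-1)\chi'^2$. Hence
$$
(\partial_t-\Delta_x)d\ge m(\rho)+I(\rho)-C,\qquad I(\rho)=\frac1{n-1}\int_1^\rho m^2\,dr. \tag{12}
$$

We insert (12) into (11), recalling that $\varphi'\le0$ and that $\varphi'=0$ on $[0,2]$. For each $\rho_1<\rho_\theta$,
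$$
\int_0^{\rho_1}\varphi'mJ\,d\rho=(\varphi'J)(\rho_1)-\int_0^{\rho_1}\varphi''J\,d\rho\le-\int_0^{\rho_1}\varphi''J\,d\rho .
$$
Moreover, $\partial_t\varphi=3\eta^p(\log\eta)\varphi$, while $|\varphi'|$ and $-\varphi''$ are at most $C\eta^p\varphi$. Letting $\rho_1\uparrow\rho_\theta$, we arrive at
$$
z'(t)\le\int_{S^{n-1}}\int_0^{\rho_\theta}\Big(C_1\eta^{p+1/2}\varphi+\varphi'I\Big)_+J\,d\rho\,d\theta, \tag{13}
$$
where $C_1$ depends only on $n$.

*Step 3.* By (10), there is an $a\in[1,2]$ such that
$$
\int_{\{\rho_\theta>a\}}J(a,\theta)\,d\theta\le\operatorname{Vol}_tB_t(x,2)\le C. \tag{14}
$$
Let $3\le\rho<\rho_\theta$. There are two cases.

Suppose first that $J(\rho,\theta)\ge e^{\rho^p/2}J(a,\theta)$. Then
$$
\frac{\rho^p}2\le\int_a^\rho m\,dr\le\sqrt{(n-1)\rho\,I(\rho)} .
$$
Since $\varphi'=-p\rho^{p-1}\varphi$ and $3p-2\ge p+1$, this gives
$$
\varphi'I\le-\frac{\rho^{p+1}}{4(n-1)}\,\varphi .
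$$
So the integrand in (13) vanishes at such a point whenever $\rho\ge\rho_0$, for some $\rho_0=\rho_0(n)\ge3$.

Suppose instead that $J(\rho,\theta)<e^{\rho^p/2}J(a,\theta)$. Then the integrand is at most
$$
C_1\rho^{7/2}e^{-\rho^{3/2}/2}J(a,\theta).
$$
By (14), these points contribute at most $C$.

Finally, the region $\rho\le\rho_0$ contributes at most $C\operatorname{Vol}_tB_t(x,\rho_0)$, which is bounded by (10). Hence $z'(t)\le C$. ∎

## 6. Estimates on the scalar curvature at a fixed point

We now play Theorems 2 and 6 against each other. A set on which $\Lambda_{t,T}$ is bounded has bounded diameter at time $t$, and so its volume is controlled. This limits $\int_t^TW\,d\tau$ on most of the set, which in turn limits $\Lambda_{t,T}$. The resulting inequality is sublinear, and therefore it closes.

For a flow on $(0,T]$, define the scale-invariant function
$$
H(x)=\sup_{0<t\le T}\frac{\Lambda_{0,t}(x)}{T^{3/8}\,t^{1/8}}\in[0,\infty].
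$$
It is a supremum of continuous functions, so it is lower semicontinuous.

**Theorem 7.** *For every Ricci flow on $M\times(0,T]$ and every $o\in M$,*
$$
\int_{B_T(o,\sqrt T)}e^{cH^2}\,dV_T\le C\,T^{n/2}.
$$

*Proof.* By scaling, assume that $T=1$. Put $B=B_1(o,1)$ and $t_k=2^{-k}$, and define
$$
\Lambda_k=\int_{t_k}^1\sqrt W\,dt,\qquad\ell_k=\int_{t_k}^1W\,dt .
$$
These are finite continuous functions on $M$, and $\Lambda_0=0$. By (1),
$$
dV_{t_k}=t_k^{n/2}e^{\ell_k}\,dV_1 . \tag{15}
$$

For integers $j,k\ge1$, let
$$
A_{k,j}=\{x\in B:\ j-1\le\Lambda_k(x)<j\}.
$$
By (6), any two points of $A_{k,j}$ are at $d_{t_k}$-distance less than $aj$, where $a=4+2\sqrt{2n}$. Theorem 6 and (15) then give
$$
\int_{A_{k,j}}e^{\ell_k}\,dV_1\le C\exp\big((aj)^{3/2}\,t_k^{-3/4}\big). \tag{16}
$$

Set $b=a^{3/2}+1$ and
$$
F=\sup_{k\ge1}\Big(\ell_k-b\,(1+\Lambda_k)^{3/2}\,t_k^{-3/4}\Big)_+ .
$$
On $A_{k,j}$ we have $1+\Lambda_k\ge j$. Bounding the supremum by a sum and using (16), we get
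$$
\int_Be^F\,dV_1\le\operatorname{Vol}_1B+C\sum_{j,k\ge1}\exp\big(-j^{3/2}\,2^{3k/4}\big)\le C. \tag{17}
$$

Now fix a point of $B$ at which $F$ is finite. Since $t_{k-1}-t_k=t_k$ and $W\ge0$, the Cauchy–Schwarz inequality gives
$$
\Lambda_k-\Lambda_{k-1}\le\sqrt{t_k\ell_k}\le t_k^{1/2}\sqrt F+\sqrt b\;t_k^{1/8}(1+\Lambda_k)^{3/4}. \tag{18}
$$
We sum over $k\le N$ and use $\Lambda_k\le\Lambda_N$ to obtain
$$
\Lambda_N\le C\sqrt F+C(1+\Lambda_N)^{3/4}.
$$
As $\Lambda_N$ is finite, the last term can be absorbed. Thus $1+\Lambda_N\le C(1+\sqrt F)$ for every $N$.

Putting this back into (18) and summing over $k>N$ yields
$$
\Lambda_{0,t_N}\le C(1+\sqrt F)\,t_N^{1/8}\qquad(N\ge0).
$$
Since $\Lambda_{0,t}$ is nondecreasing in $t$, we conclude that $H\le C(1+\sqrt F)$. The theorem follows from (17). ∎

## 7. Convergence of the distance at the initial time

We can now state the main result. Let
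$$
K_j=\{H\le j\},\qquad G=\bigcup_{j\ge1}K_j .
$$

**Theorem 8.** *Let $g(t)$, $0<t\le T$, be any smooth Ricci flow on a closed connected manifold $M$. The sets $K_j$ are compact, and for every $o\in M$,*
$$
\operatorname{Vol}_T\big(B_T(o,\sqrt T)\setminus K_j\big)\le C\,T^{n/2}e^{-cj^2}.
$$
*In particular, $G$ has full measure. For all $x,y\in G$, the limit*
$$
d_0(x,y)=\lim_{t\downarrow0}d_t(x,y)
$$
*exists and is finite. The convergence is uniform on each $K_j\times K_j$, and it holds in $L^q(M\times M)$ for every $q<\infty$. Moreover, for $x,y\in G$ and $0\le s<t\le T$,*
$$
d_s(x,y)\le d_t(x,y)+\big(H(x)+H(y)\big)\,T^{3/8}t^{1/8}+2\sqrt{2nt}. \tag{19}
$$

*Proof.* The sets $K_j$ are closed because $H$ is lower semicontinuous. The volume bound follows from Theorem 7 and Markov's inequality. Finitely many balls of radius $\sqrt T$ cover $M$, so $M\setminus G$ is a null set.

On $K_j$ we have $\Lambda_{0,t}\le jT^{3/8}t^{1/8}$. Lemma 3 therefore gives uniform convergence on $K_j\times K_j$ to a finite limit. Inequality (19) follows from (6) when $s>0$, and by passing to the limit when $s=0$.

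Finally, (19) with $t=T$ bounds all the functions $d_s$ by a single function. By Theorem 7, this function lies in every $L^q(M\times M)$ with $q<\infty$, and dominated convergence completes the proof. ∎

Thus every such flow determines an *initial metric space* $X$, obtained from $(G,d_0)$ by identifying points at distance zero and completing. The space $X$ may be a single point, as it is for an Einstein metric expanding from a point. By Theorem 5, $G$ cannot in general be replaced by $M$, and $(M,d_t)$ need not converge in the Gromov–Hausdorff sense. The next result gives conditions under which the stronger modes of convergence do hold.

**Corollary 9.** *Let $g(t)$ be as in Theorem 8.*

1. *Any two uniform limits of $d_t$ along sequences $t_i\downarrow0$ coincide. In particular, if the functions $d_t$ are equicontinuous on $M\times M$, then they converge uniformly.*
2. *Suppose that $R$ is bounded below, that $\operatorname{Vol}_tM$ is bounded above, and that for each $r>0$,*
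$$
\liminf_{t\downarrow0}\ \inf_{x\in M}\operatorname{Vol}_tB_t(x,r)>0 .
$$
*Then $X$ is compact, and $(M,d_t)\to X$ in the Gromov–Hausdorff sense.*

*Proof.* A uniform limit is continuous and agrees with $d_0$ on the dense set $G\times G$. Together with the Arzelà–Ascoli theorem, this proves the first part.

For the second part, suppose that $R\ge-A$ with $A\ge0$. As $t\downarrow0$, the measures $e^{-At}dV_t$ increase to a finite measure $\mu$ that is absolutely continuous with respect to $dV_T$. Hence
$$
\sup_t\operatorname{Vol}_t(M\setminus K_j)\le e^{AT}\mu(M\setminus K_j)\longrightarrow0\qquad(j\to\infty).
$$
Given $r>0$, we can therefore choose $j$ so that $K_j$ meets every ball $B_t(x,r)$ for all small $t$. Passing to the limit, every point of $X$ is within distance $r$ of the image of $K_j$.

This image is compact, since $d_0$ is continuous on $K_j\times K_j$. As $r$ is arbitrary, $X$ is totally bounded and hence compact. Uniform convergence on $K_j\times K_j$ now gives
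$$
\limsup_{t\downarrow0}d_{GH}\big((M,d_t),X\big)\le2r
$$
for every $r>0$. ∎

The constants in Theorem 7 do not depend on the flow, so it can also be applied on long time intervals. The King–Rosenau solution shows that the diameter of an ancient flow can grow linearly in $|t|$. Distances between typical points grow much more slowly.

**Corollary 10.** *For every Ricci flow on $M\times(-\infty,0]$, there is a set of full measure such that any two of its points $x,y$ satisfy*
$$
\limsup_{t\to-\infty}\frac{d_t(x,y)}{\sqrt{|t|\log|t|}}\le C .
$$

*Proof.* Let $T_k=2^k$, and let $H_k$ be the function $H$ for the flow $g(t-T_k)$, $0<t\le T_k$. For large $k$, the ball in Theorem 7 is all of $M$. Hence
$$
\operatorname{Vol}_{g(0)}\big\{cH_k^2>(\tfrac n2+1)\log T_k\big\}\le C/T_k .
$$
By the Borel–Cantelli lemma, almost every point satisfies $H_k\le C\sqrt{\log T_k}$ for all large $k$. For $-T_k<t\le-T_k/2$, inequality (19) gives
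$$
d_t(x,y)\le\operatorname{diam}(M,g(0))+\sqrt{T_k}\,\big(H_k(x)+H_k(y)+2\sqrt{2n}\big),
$$
and the claim follows. ∎
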